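\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\Prob}{\mathbf P}\newcommand{\Ex}{\mathbf E}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Crit}{\operatorname{Crit}}\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title[Preperiodic points and the equidistribution conjecture]
{Preperiodic points over finitely generated fields and the Galois equidistribution conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

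\begin{document}

\begin{abstract}
We prove that, for a polarized endomorphism of a projective variety over a finitely generated subfield of $\CC$, the Galois orbits of any generic sequence of preperiodic points equidistribute to the canonical measure. This is the case of preperiodic points and archimedean places of the equidistribution conjecture of Yuan and Zhang. There is no restriction on the dimension or on the embedding of the field. The main step is to show that Galois orbits of preperiodic points move uniformly little when the embedding is deformed.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the distribution of Galois orbits of preperiodic points over a finitely generated subfield of $\CC$. We determine it by following these points along deformations of the complex embedding and comparing their paths with varieties that do not move.

\subsection{Background}

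Over a number field, the equidistribution of points of small height was discovered by Szpiro, Ullmo and Zhang \cite{SUZ} for abelian varieties. It was proved for tori by Bilu \cite{Bi}, for rational functions in \cite{BR,CL,FRL}, and for all polarized endomorphisms by Yuan \cite{Yu}. In particular, the Galois orbits of a generic sequence of preperiodic points converge to the canonical measure at every complex embedding.

A polarized endomorphism over $\CC$ need not be defined over a number field, but it is defined over a finitely generated field $K\subset\CC$. Moriwaki \cite{Mo} constructed heights over such fields. When $K$ is transcendental, the archimedean part of his product formula is an integral over a continuum of embeddings, and the given embedding has measure zero. The variational method therefore gives equidistribution only on average over the embeddings. The problem is to remove the average.

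\subsection{Notation and convention}\label{sect:NC}

Let $K\subset\CC$ be a finitely generated field. A \emph{system} over $K$ is a reduced projective $K$-scheme $X$ with a morphism $f:X\to X$ such that $f^*\mathcal L\cong\mathcal L^{\otimes d}$ for an ample line bundle $\mathcal L$ and an integer $d\ge2$. A \emph{point} of $X$ is a closed point, and we put $x_j=f^j(x)$. The uniform probability measure on the complex points lying over $x$, which form a Galois orbit, is denoted by $\mu_x$. A sequence of points of an integral scheme $Y$ is \emph{generic in $Y$} if each proper closed subset contains only finitely many terms.

By Lemma~\ref{lem:extension}, we may and do assume that $X\subset\PP^N_K$ and that $f$ extends to an endomorphism of $\PP^N_K$ whose critical locus $\Crit$ contains no component of $X$. Let $F$ be a homogeneous lift of it, let $G=\lim d^{-n}\log\|F^n\|$, and let $\mathcal T$ be the closed positive current on $\PP^N(\CC)$ with potential $G$, normalized to have mass one. The \emph{canonical measure} of an integral closed subscheme $Y\subset\PP^N_K$ is
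\[
\mu_Y=\mathcal T^{\dim Y}\wedge[Y(\CC)]/\deg Y .
\]
Since $G$ is continuous, $\mu_Y$ does not charge nowhere dense algebraic subsets of $Y(\CC)$.

Except in Conjecture~\ref{conj}, Theorems~\ref{thm:main1intro} and \ref{thm:main1}, and the appendix, we take $K=\QQ(t)$, where $t$ is a tuple of $b\ge1$ variables. It is embedded in $\CC$ by a point $t_0\in\CC^b$ with algebraically independent coordinates. We fix a closed ball $U$ centered at $t_0$, near which $F$ defines a holomorphic family of endomorphisms $f_t$. A subscript $t$ indicates specialization at $t$, and complex objects without a subscript are taken at $t_0$. For fixed $Y$, the measure $\mu_{Y,t}$ is weakly continuous at $t_0$, because $Y_t$ is a flat family there and $G_t$ is jointly continuous.

Distances refer to the Fubini--Study form $\omega$. The letters $C,c$ denote positive constants which may change from line to line. Like the numbered constants and the meaning of ``large'', they never depend on the preperiodic point. A \emph{dyadic} number is a power of $2$.

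\subsection{Galois equidistribution conjecture and known results}

\begin{Conjecture}[Galois equidistribution]\label{conj}
Let $(X,f)$ be a geometrically integral system over a finitely generated field $K\subset\CC$. If $(x^{(n)})$ is a sequence of preperiodic points which is generic in $X$, then $\mu_{x^{(n)}}\to\mu_X$ weakly.
\end{Conjecture}

The problem goes back to Zhang \cite[\S3]{Zh}. In the form above, it is the case of preperiodic points and archimedean places of \cite[Conjecture~5.4.1]{YZ}. Genericity cannot be weakened to avoidance of the preperiodic subvarieties, in view of the counterexamples to the dynamical Manin--Mumford conjecture in \cite{GTZ}.

Yuan's theorem settles the case of number fields. For divisorial places of function fields, there are the analogous theorems of Faber \cite{Fa} and Gubler \cite{Gu}. We refer to Guo, Shang, Yang and Yuan \cite{GSYY} for recent work on the conjecture of Yuan and Zhang. Averaged statements are due to Moriwaki \cite{Mo}, Yuan and Zhang \cite[\S5.4]{YZ}, and Chen and Moriwaki \cite{CM}. We use the following one.

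\begin{Theorem}[Chen--Moriwaki]\label{thm:average}
Let $(x^{(n)})$ be a sequence of preperiodic points which is generic in an integral closed subscheme $Y\subset\PP^N_K$. Let $\varphi$ be a continuous function on $\PP^N(\CC)$, and let $\psi$ be a bounded measurable function supported near $t_0$. Then, with respect to Lebesgue measure,
\[
\int\psi(t)\,\mu_{x^{(n)},t}(\varphi)\,dt\longrightarrow\int\psi(t)\,\mu_{Y,t}(\varphi)\,dt .
\]
\end{Theorem}

This is the equidistribution theorem of \cite{CM}, which holds over any measurable set of places, for the adelic structure on $\QQ(t)$ given by the Fubini--Study polarization. Its hypothesis on heights is satisfied, since the density of preperiodic points forces $Y$ to have canonical height zero.

The next example shows that Conjecture~\ref{conj} cannot be obtained from a statement about all sequences whose heights tend to zero.

\begin{Example}
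Let $b=1$ and $f(z)=z^2$. By the box principle, for large $n$ there is a non-zero $P_n\in\ZZ[t]$ of degree at most $n$, with coefficients bounded by $e^n$, such that $|P_n(t_0)|\le e^{-n^2/3}$. The points $P_n^{1/n^2}$ have positive Moriwaki heights of size $O(1/n)$. Yet all their conjugates lie in the disc $|z|\le e^{-1/3}$.
\end{Example}

\subsection{Results and ideas}\label{sect:results}

\begin{Theorem}[Theorem~\ref{thm:main1}]\label{thm:main1intro}
Conjecture~\ref{conj} holds.
\end{Theorem}

We deduce it from a theorem which is uniform in the preperiodic point. Let $x$ be a point of degree $D$. Its closure in $\mathbb A^b\times\PP^N$ is finite \'etale of degree $D$ over a Zariski neighborhood of $t_0$. Choose a unit vector $\xi\in\CC^b$ uniformly at random, and set
\[
t(\tau)=t_0+\exp(-e^\tau)\,\xi\qquad(\tau_0\le\tau\le\infty).
\]
Here $\tau_0\ge0$ is fixed so that the radius of $U$ is at least $\exp(-e^{\tau_0}/2)$. Almost surely this segment lies in the Zariski neighborhood. Choose one of the $D$ points over $t_0$ uniformly at random and continue it along the segment. We obtain a \emph{random path} $x(\tau)$ in $\PP^N(\CC)$, and we call $\tau$ the \emph{time}. The path $x_j(\tau)=f_{t(\tau)}^j(x(\tau))$ has the law of the random path of $x_j$. For an interval $I$, put
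\[
o_j(I)=\diam x_j(I).
\]

\begin{Theorem}[Theorem~\ref{thm:main2}]\label{thm:main2intro}
Let $(X,f)$ be a system over $\QQ(t)$ and let $\delta>0$. Then
\[
\Prob\bigl(o_0[T,\infty]\ge\delta\bigr)\to0
\quad\text{and}\quad
\Prob\Bigl(\max_{0\le j\le T}o_j[T,2T]\ge\delta\Bigr)\to0
\]
as $T\to\infty$, uniformly in the preperiodic point $x\in X$.
\end{Theorem}

This statement does not depend on the projective embedding, since an isomorphism over $K$ extends over a neighborhood of $t_0$.

We outline the proof. As preperiodic points have height exactly zero, all the paths $x_j(\tau)$ have bounded mean energy. That alone permits slow motion over a long time. To exclude it, we show that a Galois orbit cannot be concentrated on few Bowen balls, while few Bowen balls meet a given variety in a large set. We also show that, outside a tiny set of times, a path stays extremely close to a \emph{constant} variety, that is, one independent of the time. Together, these facts imply that $x_j$ can move only if some later iterate has moved earlier.

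We then trace a motion through later iterates and earlier times. The energy bound limits the number of iterates involved. Pulling back a constant variety over these iterates, we find that the motion is impossible unless the orbit comes extremely close to an invariant closed subset of smaller dimension. This is ruled out by induction and Theorem~\ref{thm:average}.

\subsection{Organization}

The paper has six sections and an appendix. In \S\ref{sect:paths}, we prove the energy bound. In \S\ref{sect:Bowen}, we study Bowen balls, and in \S\ref{sect:constant} we compare paths with constant varieties. The propagation of motion is treated in \S\ref{sect:motion}, and the theorems are proved in \S\ref{sect:application}. The appendix provides the embedding used above.

\section{Preperiodic points as paths}\label{sect:paths}

This section contains two basic properties of the random paths. From now on, all points $x$ are preperiodic points of $X$. By the definition of the paths and the \L ojasiewicz inequality, we have
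\begin{equation}\label{eq:noise}
\begin{split}
\dist\bigl(f^i(x_j(\tau)),x_{j+i}(\tau)\bigr)&\le C^i\exp(-e^\tau),\\
\dist\bigl(x_j(\tau),X(\CC)\bigr)&\le C\exp(-ce^\tau).
\end{split}
\end{equation}

\subsection{Energy}

The harmonicity used below is the familiar analytic form of the vanishing of the canonical height (cf.\ \cite{GV}).

\begin{Lemma}\label{lem:energy}
We have $\Ex\int_{\tau_0}^\infty|\dot x(\tau)|^2\,d\tau\le C$.
\end{Lemma}

\begin{proof}
Restrict to the disc $t=t_0+z\xi$, $|z|\le\rho=\exp(-e^{\tau_0}/2)$. Off a finite set, the $D$ points over $t$ are locally given by holomorphic maps $y(z)$ with holomorphic lifts $v(z)$. For some $m>n$, we have $F_t^m(v)=\lambda F_t^n(v)$ with $\lambda$ holomorphic and nowhere zero. Hence $G_t(v)=(d^m-d^n)^{-1}\log|\lambda|$ is harmonic.

Let $u(z)$ be the mean of $\log\|v\|-G_t(v)$ over the $D$ points. Then $|u|\le C$, and the Laplacian of $u$ is a fixed positive multiple of the mean of $|y'|^2$. Being bounded, $u$ extends subharmonically across the finite set. Jensen's formula gives
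\[
\int_{|z|<\rho}\log\frac{\rho}{|z|}\cdot\frac1D\sum_y|y'(z)|^2\,dA(z)\le C .
\]
Write $z=e^{-s+i\theta}$ with $s=e^\tau$. For $\tau\ge\tau_0$ the logarithm is at least $s/2$, and $s|\partial_sy|^2ds=|\partial_\tau y|^2d\tau$. The law of $\xi$ is invariant under multiplication by $e^{i\theta}$, so averaging over $\xi$ proves the lemma.
\end{proof}

\subsection{Paths near a closed subset}

\begin{Lemma}\label{lem:near}
Let $E\subset X$ be closed, let $y_n\notin E$ be preperiodic points, and let $T_n\to\infty$. Suppose that, for every $\delta>0$,
\[
\limsup_{S\to\infty}\ \limsup_{n\to\infty}\ \Prob\bigl(\diam y_n([S,T_n])\ge\delta\bigr)\le\eta .
\]
Then, for any $S_n\to\infty$ and $\delta_n\to0$,
\[
\limsup_{n\to\infty}\Prob\bigl(\dist(y_n(\tau),E(\CC))\le\delta_n\text{ for some }\tau\in[S_n,T_n]\bigr)\le\eta .
\]
\end{Lemma}

\begin{proof}
Pass to a subsequence realizing the last upper limit, and then to one which is generic in an integral closed subscheme $Y$. As $Y\not\subset E$, we have $\mu_Y(E(\CC))=0$. Given $\eta'>0$, choose $\delta$ so that the closed $2\delta$-neighborhood $\Omega$ of $E(\CC)$ has $\mu_Y(\Omega)\le\eta'$.

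Take $\sigma\in[S,S+1]$ uniformly at random. Then $t(\sigma)$ has a bounded density. By Theorem~\ref{thm:average}, the law of $y_n(\sigma)$ tends to an average of the measures $\mu_{Y,t}$, and this average tends to $\mu_Y$ as $S\to\infty$. For large $n$, the event in question implies that $y_n(\sigma)\in\Omega$ or $\diam y_n([S,T_n])\ge\delta$. The upper limit is thus at most $\eta+\eta'$.
\end{proof}

\section{Galois orbits and Bowen balls}\label{sect:Bowen}

In this section, we compare two counts of \emph{Bowen balls}
\[
B_k(y,\eps)=\{y'\in\PP^N(\CC)\mid\dist(f^i(y),f^i(y'))\le\eps\text{ for }0\le i\le k\}.
\]

\subsection{Degrees and lifts}

For $0\le r\le N$, let $\beta_r(x)$ be the logarithm of the least degree of an integral closed subscheme of $\PP^N_K$ which contains $x$ and has dimension at most $r$. Put $\beta_{-1}=\infty$. Then $\beta_{-1}\ge\beta_0\ge\dots\ge\beta_N=0$. Taking images and inverse images, we see that
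\begin{equation}\label{eq:Lipschitz}
|\beta_r(f(x))-\beta_r(x)|\le N\log d\qquad(0\le r\le N).
\end{equation}

\begin{Lemma}\label{lem:lift}
Every geometric point over $x$ has a lift $v\in\overline K^{N+1}$ with finite $F$-orbit. There is a non-zero $\Delta\in\ZZ[t]$, independent of $x$, such that all such lifts have the following properties.
\begin{enumerate}
\item[(a)] The coordinates of $\Delta v$ are integral over $\ZZ[t]$. They have degree at most $C$ for every extension to $\overline K$ of the total degree valuation.
\item[(b)] We have $C^{-1}\le\|\iota(v)\|\le C$ for every embedding $\iota:\overline K\to\CC$ with $\iota(t)\in U$.
\item[(c)] If $r\ge1$ and $\beta_{r-1}(x)>N\log M$, then the values at $v$ of the forms of degree $M$ over $K$ span a $K$-space of dimension at least $M^r/r!$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $F^m(v)=\lambda F^n(v)$ with $m>n$, we can rescale $v$ to make $\lambda=1$. For each absolute value, the Nullstellensatz gives $\|F(w)\|\ge a\|w\|^d$ with some $a>0$. A vector with finite orbit then satisfies $\|v\|^{d-1}\le1/a$.

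For the non-archimedean absolute values bounded by $1$ on $\ZZ[t]$, we may take $a=|\Delta|$, where $\Delta$ is a common denominator in the Nullstellensatz identities. For the degree valuation, and for $t\in U$, we may take $a$ to be a constant. This proves (a) and the upper bound in (b). The lower bound follows in the same way from $\|F_t(w)\|\le C\|w\|^d$.

If (c) fails, then any $r$ affine coordinates of $x$ satisfy a non-zero polynomial of degree at most $M$. A component through $x$ of the zero locus of these polynomials has dimension at most $r-1$. By B\'ezout's inequality its degree is at most $M^N$, a contradiction.
\end{proof}

\subsection{Non-concentration}

We recall Yomdin's reparametrization theorem \cite{Yo,Gr2}; see \cite{Bu} for this form.

\begin{Theorem}[Yomdin]\label{thm:Yomdin}
Let $f$ be a $C^\infty$ self-map of a compact Riemannian manifold of dimension $n$, and let $\eta>0$. There are $\eps,C>0$ such that every $B_k(y,\eps)$ is covered by the images of at most $Ce^{\eta k}$ maps $\phi$ defined on $[0,1]^n$ for which all $f^i\circ\phi$, $0\le i\le k$, are $1$-Lipschitz.
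\end{Theorem}

Fix a small $\eps_0>0$ such that this holds on $\PP^N(\CC)$ with $e^\eta=d^{1/20}$ and $\eps=3\eps_0$. Put $\eps_1=\eps_0/4$. The next proof uses an interpolation determinant in the manner of \cite{BP,La}.

\begin{Proposition}\label{prop:nonconcentration}
There is $c_0>0$ with the following property. Let $k$ be large, let $1\le r\le N$, and suppose that $\beta_{r-1}(x)>Nk\log d$ and $\sqrt k\le\tau\le c_0k$. Let $\Omega_\xi\subset\PP^N(\CC)$ depend measurably on $\xi$ and be covered by $d^{(r-1/4)k}$ balls $B_k(y,3\eps_0)$. Then
\[
\Prob(x(\tau)\in\Omega_\xi)\le e^{-c_0k}.
\]
\end{Proposition}

\begin{proof}
Let $R$ be a constant integer to be chosen, and put $k'=\lfloor k/R\rfloor$ and $A=d^{k'}$.

\emph{Step 1: choice of forms.}
The polynomial ring is generated over $K[F]$ by monomials of degree at most $(N+1)(d-1)$. Hence it is generated over $K[F^{k'}]$ by the products $p=\prod_{i<k'}m_i\circ F^i$ of such monomials, and $\deg p<(N+1)A$. The forms of degree $A^R$ are therefore spanned by the products
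\[
\sigma=\prod_{l=0}^Rp_l\circ F^{lk'},\qquad\sum_lA^l\deg p_l=A^R,
\]
where $p_0,\dots,p_{R-1}$ are as above and $p_R$ is a monomial of degree at most $1$. For $l<R$, the degree of $p_l$ is determined modulo $A$ by the preceding degrees. So there are at most $(N+1)^R$ sequences $(\deg p_l)_l$.

Let $v$ be a lift as in Lemma~\ref{lem:lift}. By (c), we can choose products $\sigma_1,\dots,\sigma_h$ with the same sequence of degrees, such that the $\sigma_a(v)$ are linearly independent over $K$ and $cd^{rk}\le h\le Cd^{Nk}$.

\emph{Step 2: lower bound.}
Let $K'/K$ be a finite Galois extension containing the coordinates of $v$, with group $\Gamma$. Choose $\gamma_1,\dots,\gamma_h\in\Gamma$ such that $\Theta=\det(\sigma_a(\gamma_{a'}v))\ne0$. Each $\sigma_a$ is a product of $O(k)$ coordinates of iterates of $F$. By Lemma~\ref{lem:lift}~(a), multiplying the norm of $\Theta$ by $\Delta^n$, for some $n\le Ckh|\Gamma|$, gives a non-zero $P\in\ZZ[t]$ of degree at most $Ckh|\Gamma|$.

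Let $P_*$ be the homogeneous part of $P$ of top degree. Jensen's formula on complex lines gives
\[
\Ex\log|P(t(\tau))|\ge-e^\tau\deg P+\Ex\log|P_*(\xi)|\ge-(e^\tau+C)\deg P .
\]
For the last inequality, average first over the arguments of the coordinates of $\xi$. The resulting Mahler measure is at least the modulus of an extreme term of $P_*$, and so at least $\min_i|\xi_i|^{\deg P}$.

Almost surely, $t\mapsto t(\tau)$ extends to an embedding $\iota:K'\to\CC$. Since $\Delta$ is bounded on $U$, we obtain
\begin{equation}\label{eq:lower}
\Ex\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\log|\iota\gamma\Theta|\ge-Ckhe^\tau .
\end{equation}

\emph{Step 3: upper bound.}
Fix $\xi$ and put $t=t(\tau)$. By Lemma~\ref{lem:lift}~(b), there is a constant $C_0$, independent of $R$, with the following property. If $y$ is an iterate of one of the vectors $\iota\gamma v$ and $\|w\|\le C_0^{-k'}$, then $C^{-1}\le\|F_t^i(y+w)\|\le C$ for $i\le k'$. Put $\rho=(2C_0)^{-k'}$, and choose $R$ so that $\rho^{-2N}\le d^{k/20}$.

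Subdivide the cubes in Theorem~\ref{thm:Yomdin}. We cover $\Omega_\xi$ by $Cd^{(r-3/20)k}$ sets whose images under $f^i$, $i\le k$, have diameter at most $\rho$. Since $\tau\ge\sqrt k$, their images under $f_t^i$ have diameter at most $2\rho$.

Let $y,y'$ be two of the vectors $\iota\gamma v$ lying over the same set. Then
\[
F_t^{lk'}(y')=\lambda_l\bigl(F_t^{lk'}(y)+w_l\bigr),\qquad\|w_l\|\le C\rho\le\tfrac12C_0^{-k'}.
\]
Applying $F_t^{k'}$ shows that $|\lambda_l|^A\le C$. Thus $\sigma_a(y')$ is the product of a bounded scalar, independent of $a$, and of the value at $(w_l)$ of a polynomial determined by $a$ and $y$. This polynomial is bounded by $C^k$ when all $\|w_l\|\le C_0^{-k'}$. Truncate its Taylor series below order $J$. The column $(\sigma_a(y'))_a$ then lies within $C^k2^{-J}$ of a subspace of $\CC^h$ which depends only on $y$ and has dimension at most $J^{(N+1)(R+1)}$.

Take $J=\lceil e^{c_1k}\rceil$, with $c_1>0$ so small that this dimension is at most $Cd^{k/20}$. All columns coming from points of $\Omega_\xi$ now lie within $C^k2^{-J}$ of a single subspace, of dimension $h'\le Cd^{(r-1/10)k}$. If $n$ columns of $\iota\gamma\Theta$ come from $\Omega_\xi$, then multilinearity and Hadamard's inequality give
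\[
\log|\iota\gamma\Theta|\le Ckh-(n-h')J\log2 .
\]
The mean of $n$ over $\gamma$ and $\xi$ is $h\,\Prob(x(\tau)\in\Omega_\xi)$. By \eqref{eq:lower}, this probability is at most $h'/h+Cke^\tau/J$. The proposition follows for small $c_0$.
\end{proof}

\subsection{Loose points}

The degree of an algebraic set $Y\subset\PP^N(\CC)$ means the sum of the degrees of its components. We call $y\in\PP^N(\CC)$ \emph{$k$-loose for $Y$} if $Y\cap B_k(y,\eps_0)$ contains at least $d^{2k/5}$ points at mutual distance at least $d^{-k/2}$. The following count adapts the volume arguments of Gromov \cite{Gr1} and Briend--Duval \cite{BD}.

\begin{Lemma}\label{lem:loose}
Let $k$ be large, and suppose that $\dim Y\le r$ and $\deg Y\le d^{k/10}$. Then the $k$-loose points are covered by $d^{(r-1/4)k}$ balls $B_k(y,3\eps_0)$. If $r=0$, there are none.
\end{Lemma}

\begin{proof}
The last assertion is clear. Choose a maximal family of loose points, none of which lies in the ball $B_k(\cdot,3\eps_0)$ of another, and let $n$ be its cardinality. Embed $Y$ by $(f^0,\dots,f^k)$ in $(\PP^N)^{k+1}$, equipped with the form $d^k\omega_0+\omega_1+\dots+\omega_k$, where $\omega_i$ comes from the $i$-th factor. The image contains $nd^{2k/5}$ points at mutual distance at least $\eps_0$.

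By Lelong's inequality, a component through one of these points has volume at least $c$ in the ball of radius $\eps_0/2$ about it. This constant is independent of $k$, since the metric is uniformly comparable to a Euclidean metric on a product of charts. The total volume of the image of a component $V$ is at most $C(3d^k)^r\deg V$. Hence $n\le Cd^{(r-3/10)k}$.
\end{proof}

For $\Sigma\subset\PP^N(\CC)$, let $\mathcal H(\Sigma)$ be the infimum of $\sum\diam\Sigma_i$ over the countable covers of $\Sigma$. It is subadditive, and $\mathcal H(\Sigma)\ge\diam\Sigma$ for connected $\Sigma$. Also $\mathcal H(x(Q))\le\int_Q|\dot x|$ for a measurable set of times $Q$.

\begin{Remark}\label{rem:content}
Let $k$ be large and let $I\subset[\sqrt k,\infty)$ be an interval with $o_i(I)\le\eps_1$ for $0\le i\le k$. Suppose that some $y\in x(I)$ is not $k$-loose for $Y$. By \eqref{eq:noise}, every point within $e^{-k^2}$ of $x(I)$ belongs to $B_k(y,\eps_0)$. The set $Y\cap B_k(y,\eps_0)$ is covered by $d^{2k/5}$ balls of radius $d^{-k/2}$. Therefore
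\[
\mathcal H\bigl(\{y'\in x(I)\mid\dist(y',Y)\le e^{-k^2}\}\bigr)\le4d^{-k/10}.
\]
\end{Remark}

\section{Approximation by constant varieties}\label{sect:constant}

We now place the paths near varieties which do not depend on the time, so that the results of \S\ref{sect:Bowen} apply to them.

\subsection{Chow forms}

Fix an integer $C_2\ge1$ such that, for large $\Lambda$ and $k=\lfloor C_2\Lambda\rfloor$,
\begin{equation}\label{eq:C2}
2\Lambda\le c_0k,\qquad d^{N\Lambda}e^\Lambda\le d^{k/10}.
\end{equation}
Then fix $C_1>C_2N\log d+1$ large enough for the next lemma.

\begin{Lemma}\label{lem:constant}
Let $T$ be large and let $\beta_r(x)\le T/C_1$. There are an algebraic set $Y_\xi\subset\PP^N(\CC)$ and a set $Q_\xi\subset[T,\infty)$, depending measurably on $\xi$ but not on the point chosen over $t_0$, such that
\[
\dim Y_\xi\le r,\qquad\deg Y_\xi\le e^T,\qquad|Q_\xi|\le e^{-T/3},
\]
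and $\dist(x(\tau),Y_\xi)\le\exp(-e^{T/3})$ for all $\tau\in[T,\infty)\setminus Q_\xi$.
\end{Lemma}

\begin{proof}
We may assume $r<N$. Put $B=\lceil e^{T/C_1}\rceil$. Any $r+1$ affine coordinates of $x$ satisfy a relation of degree at most $B$ over $K$. Take one with as few monomials as possible and with coprime coefficients in $\QQ[t]$.

Homogenize its monomials and evaluate them at the conjugates of $\Delta v$. By minimality, the resulting matrix has a one-dimensional kernel. So the coefficient vector, multiplied by some $\lambda\in\overline K^\times$, is a vector of minors. By Lemma~\ref{lem:lift}~(a), these minors are integral over $\QQ[t]$ and have degree at most $B^C$. Coprimality implies that $\lambda$ is integral. Its norm is then a polynomial, so $\lambda$ has non-negative degree for some extension of the degree valuation. Thus the coefficients have degree at most $B^C$.

Let $\mathcal V\subset\mathbb A^b\times\mathbb A^N$ be a component through $x$ of the zero locus of these relations. It has degree at most $B^C$, and its generic fiber has dimension $r'\le r$. Let $\Phi(t;u_0,\dots,u_{r'})$ be the Chow form of the projective closure of this fiber, with coprime coefficients in $\QQ[t]$. Its degrees in $t$ and in each $u_i$ are at most $P=B^C$ (cf.\ \cite[\S2.1]{DKS}). The exponent $C$ does not depend on $C_1$.

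Write $\Phi(t_0+z\xi;u)=\sum_{a\le P}z^a\Phi_a(u)$, and use the supremum norm on the product of unit balls. With $s=e^\tau$, let $Q_\xi$ consist of the $\tau\ge T$ for which two non-zero numbers among the $e^{-as}\|\Phi_a\|$ have ratio in $[e^{-\sqrt s},e^{\sqrt s}]$. Each pair contributes measure at most $Ce^{-T/2}$. Hence $|Q_\xi|\le CP^2e^{-T/2}\le e^{-T/3}$.

Outside $Q_\xi$, one index $a$ dominates. For each index which does so somewhere, choose such a time $\tau_a$, say the first in an enumeration of the rationals. The non-zero form $\Phi(t(\tau_a);\cdot)$ is the Chow form of an effective cycle. Let $Y_\xi$ be the union of the supports of these cycles. Its degree is at most $P(P+1)\le e^T$.

Suppose that $a$ dominates at $\tau\notin Q_\xi$. After normalization to norm $1$, the forms at $\tau$ and $\tau_a$ differ by at most $CP\exp(-e^{T/2})$. The first vanishes whenever all $u_i$ vanish at $y=x(\tau)$. We claim that the second, say $\Psi$, takes at some such unit vectors $u_i$ a value of modulus at least
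\[
\bigl(\dist(y,Y_\xi)/C\bigr)^{(N+1)P}.
\]
This is an estimate of a kind standard in elimination theory (cf.\ \cite{Ph}). To see it, start with unit vectors at which $|\Psi|=1$. As a function of $u_0$ alone, $\Psi=\lambda\prod_l u_0(y_l)$, where the $y_l$ are unit vectors over $Y_\xi$ and $|\lambda|$ is at least the current value of $|\Psi|$. The mean of $\log|u_0(y_l)|$ over the unit forms vanishing at $y$ is at least $\log\dist(y,Y_\xi)-C$. We can thus replace $u_0$ by such a form, losing at most a factor $(\dist(y,Y_\xi)/C)^P$. Repeating this for each $u_i$ proves the claim. Comparing the two bounds gives the required distance.
\end{proof}

By Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:short}
\Ex\int_Q|\dot x|\le C(\Ex|Q|)^{1/2}
\end{equation}
for any random set of times $Q$. In particular, the motion during $Q_\xi$ is very small with high probability.

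\subsection{Regular times}

We call $T$ \emph{regular} for $x$ if no $\beta_r(x)$ lies in $[T/C_1,C_1T]$. In that case there is an $r$ with $\beta_r(x)<T/C_1$ and $\beta_{r-1}(x)>C_1T$. There is an integer $C_3$ such that a geometric progression of ratio $2$ contains at most $C_3$ times which are not regular for a given $x$.

\begin{Proposition}\label{prop:cause}
Let $T$ be large and regular for $x$. With probability at least $1-e^{-cT}$, the following holds for all $\tau\ge T$: if $o_i[T,\tau]\le\eps_1$ for all $0\le i\le C_2T$, then $o_0[T,\tau]\le e^{-cT}$.
\end{Proposition}

\begin{proof}
Take $r$ as above, $k=\lfloor C_2T\rfloor$, and $Y_\xi,Q_\xi$ from Lemma~\ref{lem:constant}. By Lemma~\ref{lem:loose} and Proposition~\ref{prop:nonconcentration}, $x(T)$ is $k$-loose for $Y_\xi$ with probability at most $e^{-c_0k}$. If it is not loose and the hypothesis holds, then Remark~\ref{rem:content} gives
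\[
o_0[T,\tau]\le4d^{-k/10}+\int_{Q_\xi}|\dot x| .
\]
We conclude by \eqref{eq:short} and Markov's inequality.
\end{proof}

\begin{Proposition}\label{prop:rest}
Let $T$ be large, $T\le\Lambda\le T^{3/2}$ and $0\le i\le\Lambda$. Suppose that
\begin{equation}\label{eq:gap}
\beta_r(x_i)\le T/C_1,\qquad\beta_{r-1}(x)\ge C_1\Lambda .
\end{equation}
Let $Y_\xi,Q_\xi$ be given by Lemma~\ref{lem:constant} for $x_i$. Let $\Sigma$ be the set of $x(\tau)$ with $\tau\in[T,2T]$ such that $\tau\in Q_\xi$ or $\dist(x(\tau),f^{-i}(Y_\xi))\le\exp(-e^{T/5})$. Then $\mathcal H(\Sigma)\le e^{-cT}$ with probability at least $1-e^{-cT}$.

In particular, if $T$ is large and regular for $x$, then
\begin{equation}\label{eq:regular}
\Prob\bigl(o_0[T,2T]>e^{-cT}\bigr)\le e^{-cT}.
\end{equation}
\end{Proposition}

\begin{proof}
Put $k=\lfloor C_2\Lambda\rfloor$ and $Y=f^{-i}(Y_\xi)$. Then $\dim Y\le r$, and $\deg Y\le d^{k/10}$ by \eqref{eq:C2}. Moreover $[T,2T]\subset[\sqrt k,c_0k]$ and $\exp(-e^{T/5})\le e^{-k^2}$.

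Divide $[T,2T]$ into equal intervals of length $\lambda$ comparable to $d^{-k/20}$. Call such an interval $I$ bad if the path is $k$-loose for $Y$ at its left end, or if $o_j(I)>\eps_1$ for some $j\le k$. In the latter case $x_j$ has energy at least $\eps_1^2/\lambda$ on $I$. By Lemma~\ref{lem:loose}, Proposition~\ref{prop:nonconcentration} and Lemma~\ref{lem:energy}, the bad intervals have expected total length at most $Te^{-c_0k}+Ck\lambda^2$.

By Remark~\ref{rem:content}, the times outside the bad intervals and outside $Q_\xi$ contribute at most $CTd^{-k/20}$ to $\mathcal H(\Sigma)$. The remaining contribution is bounded by \eqref{eq:short} and Markov's inequality. Taking $i=0$ and $\Lambda=T$ gives \eqref{eq:regular}.
\end{proof}

\subsection{Inverse images near the critical locus}

To use Proposition~\ref{prop:rest} with $i>0$, we must know that $x(\tau)$ is near $f^{-i}(Y_\xi)$. The obstruction is an invariant closed subset, akin to the exceptional sets of Dinh and Sibony \cite{DS}.

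\begin{Lemma}\label{lem:recurrence}
Let $W\subset X$ be closed and let $\alpha>0$. There is a closed $E\subset X$ with $f(E)\subset E$ and $\dim E\le\dim W$ such that the following holds for all large $q$. If $y\in X(\CC)$ and at least $\alpha q$ of the points $y,\dots,f^{q-1}(y)$ lie in $W(\CC)$, then $f^q(y)\in E(\CC)$.
\end{Lemma}

\begin{proof}
We use induction on $\dim W$, the empty set being trivial. After decreasing $\alpha$, we may treat the components of $W$ separately, so let $W$ be irreducible. If $f^n(W)\subset W$ for some $n\ge1$, take $E=\bigcup_{i<n}f^i(W)$. Otherwise
\[
W'=\bigcup_{1\le n\le2/\alpha}W\cap f^{-n}(W)
\]
has smaller dimension. At least $\alpha q/2-1$ visits to $W$ are followed by another within $2/\alpha$ steps, and so are visits to $W'$. Apply the induction hypothesis to $W'$ and $\alpha/3$.
\end{proof}

\begin{Proposition}\label{prop:alternative}
For every $R\ge1$, there is a closed $E\subset X$ with $f(E)\subset E$ and $\dim E<\dim X$ which has the following property. Let $T$ be large in terms of $R$, let $T\le\Lambda\le RT$ and $0\le i\le\Lambda$, and assume \eqref{eq:gap}. With probability at least $1-e^{-cT}$, either $o_0[T,2T]\le e^{-cT}$, or there is $\tau\in[T,2T]$ such that
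\begin{equation}\label{eq:trapped}
\dist(x_j(\tau),E(\CC))\le e^{-T}\qquad\text{for all }i\le j\le T^3.
\end{equation}
\end{Proposition}

\begin{proof}
The map $f$ is open and semialgebraic on $\PP^N(\CC)$. Hence there is $\kappa\ge2$ with
\[
\dist(y,f^{-1}(y'))\le C\dist(f(y),y')^{1/\kappa}
\]
for all $y,y'$. Put $u=e^{T/10}$. If $\dist(y,\Crit)\ge e^{-u}$ and $\dist(f(y),y')\le e^{-Cu}$, the inverse function theorem gives the better bound $e^{Cu}\dist(f(y),y')$.

Take $E$ and a fixed $q$ from Lemma~\ref{lem:recurrence}, for $W=X\cap\Crit$ and $\alpha=1/(20R\log\kappa)$. Let $\tau\in[T,2T]\setminus Q_\xi$. Call $j<i$ critical if $\dist(x_j(\tau),\Crit)<e^{-u}$.

Suppose that there are at most $T/(10\log\kappa)$ critical indices. Start from $\dist(x_i(\tau),Y_\xi)\le\exp(-e^{T/3})$ and go back one step at a time, using \eqref{eq:noise} and the two bounds above. We obtain
\[
-\log\dist(x(\tau),f^{-i}(Y_\xi))\ge e^{T/3-T/10}-Ciu\ge e^{T/5}.
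\]
If this occurs for every such $\tau$, then Proposition~\ref{prop:rest} gives the first alternative.

Otherwise, for some $\tau$, a block $[n,n+q)\subset[0,i)$ contains at least $\alpha q$ critical indices. By \eqref{eq:noise} and the \L ojasiewicz inequality, $x_n(\tau)$ lies within $Ce^{-cu}$ of a point $y\in X(\CC)$ with $f^{j-n}(y)\in\Crit$ for all these indices $j$. Here the constants depend on $q$. Then $f^{j-n}(y)\in E(\CC)$ for all $j\ge n+q$. So $\dist(x_j(\tau),E(\CC))\le C^je^{-cu}$ for $j\ge i$, which implies \eqref{eq:trapped}.
\end{proof}

\section{Propagation of motion}\label{sect:motion}

The aim of this section is Proposition~\ref{prop:key}, which is the main step of an induction. We call an index $j$ \emph{active at $T$} if $o_j[T,2T]\ge1/T$, and put
\[
p(x,T)=\Prob(\text{some $j\in[0,T]$ is active at $T$}).
\]
For $0\le r\le N+1$, consider the following statement.

\begin{enumerate}
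\item[$(H_r)$] For every $\eta>0$, there is $A$ such that $p(x,T)\le\eta$ whenever $T\ge A$ and $\beta_{r-1}(x)\ge AT$.
\end{enumerate}

Since $\beta_N=0$, the statement $(H_{N+1})$ is vacuous. \emph{Throughout this section, we fix $0\le r\le N$ and assume $(H_{r+1})$.}

Covering $[S,T]$ by the intervals $[2^nS,2^{n+1}S]$ and using \eqref{eq:regular}, we have, for large $S$ and $S\le T\le\infty$,
\begin{equation}\label{eq:sum}
\Prob\bigl(o_0[S,T]>2/S\bigr)\le Ce^{-cS}+C_3\sup_{T'}p(x,T'),
\end{equation}
where $T'$ runs through the finite times in $[S,T]$ which are not regular for $x$.

\subsection{Reach of an index}

Put $C_4=2^{C_3}C_2$, and fix a dyadic time $S$. Consider the following property of a path, an index $j$ and an integer $m\ge0$:
\begin{equation}\label{eq:reach}
\text{for all $\tau\ge S$,}\quad\max_{j\le i\le j+m}o_i[S,\tau]\le\frac{\eps_1}2\ \Longrightarrow\ o_j[S,\tau]\le\frac{\eps_1}8 .
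\end{equation}
The \emph{reach} $m(j)$ is the least $m<C_4S$ with this property, and is $C_4S$ if there is none.

\begin{Lemma}\label{lem:reach}
For every $\eta>0$, there are $m\ge1$ and $A\ge2^{C_3}$ with the following property. For every $x$, every dyadic $S\ge A$ and every $L\ge S$, the set of integers
\[
\mathcal B=\bigcup\bigl\{[j,j+m(j)]\bigm|j\le L,\ \beta_r(x_j)\ge AS,\ m(j)>m\bigr\}
\]
has expected cardinality at most $\eta L$.
\end{Lemma}

\begin{proof}
Let $j$ occur in the union. There is a dyadic $T'$, regular for $x_j$, with $m(j)/C\le T'<m(j)/C_4$. In particular $T'<S$ and $C_2T'<m(j)$. One of the following holds.
\begin{enumerate}
\item[(a)] The conclusion of Proposition~\ref{prop:cause} fails for $x_j$ and $T'$.
\item[(b)] Some index in $[j,j+C_2T']$ is active at a dyadic $T''\in[T',S]$.
\end{enumerate}
Indeed, if (b) fails, then $o_i[T',S]\le2/T'\le\eps_1/2$ for all these indices $i$. If (a) also fails, then \eqref{eq:reach} holds with $\lfloor C_2T'\rfloor<m(j)$, which is absurd.

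The expected contribution of (a) is at most $CL\sum T'e^{-cT'}$, summed over the dyadic $T'\ge m/C$. This is at most $\eta L/3$ for large $m$.

For (b), and for each dyadic $T''\in[m/C,S]$, divide the indices into blocks of length $T''$. A block containing an active index accounts for at most $CT''$ elements of $\mathcal B$. By \eqref{eq:regular}, the blocks in which $T''$ is regular for every $x_i$ contribute at most $CL\sum T''e^{-cT''}\le\eta L/3$.

By \eqref{eq:Lipschitz}, any other block contains at least $cT''$ indices $i$ for which some $\beta_{r'}(x_i)$ lies in $[T''/(2C_1),2C_1T'']$. A given $i$ has this property for boundedly many dyadic $T''$. Hence the total length of these blocks, over all $T''$, is at most $CL$.

If $A$ is large, then $\beta_r\ge AS/2$ throughout every block which can occur in (b), again by \eqref{eq:Lipschitz}. By $(H_{r+1})$, such a block contains an active index with arbitrarily small probability once $m$ and $A$ are large. This makes the last contribution at most $\eta L/3$.
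\end{proof}

\subsection{Tracing a motion}

We call a sequence of pairs $(x,T)$ \emph{admissible} if $T\to\infty$ and $\beta_{r-1}(x)/T\to\infty$. We omit the index of the sequence.

\begin{Proposition}\label{prop:key}
Assume Theorem~\ref{thm:main2intro} for systems of dimension less than $\dim X$. Let $(x,T)$ be an admissible sequence, and let $0<\eta<1$ and $A\ge1$. There are a constant $R$ and a closed $E\subset X$ such that the following holds outside an event of probability $(N+2)\eta+o(1)$. If some index in $[0,T]$ is active at $T$, then there is $\tau\in[\sqrt T,T/A]$ such that
\[
x_j\notin E\quad\text{and}\quad\dist(x_j(\tau),E(\CC))\le e^{-\sqrt T}\qquad\text{for all }RT\le j\le T^2.
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: parameters.}
Let $C_5$ be a large constant, specified in Step 3, and put $C_6=2C_1+2N\log d$. For $l=0,\dots,N+1$, we choose a length $L_l$, constants $m_l,A_l$, and times $S_l<S_l'$. The constants $m_l,A_l$ are always those of Lemma~\ref{lem:reach} for the parameter $\eta L_l/(6L_0)$, and we require
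\begin{equation}\label{eq:choice}
L_l^2>C_5\,m_l^3\,S_l'\,L_0/\eta .
\end{equation}

For $l=0$ the parameter is $\eta/6$, so $m_0,A_0$ are determined first. Let $S_0'=2T$, and let $S_0$ be the largest dyadic number not exceeding $2^{-C_3}T$. Let $L_0\ge(C_2+1)T$ be a constant multiple of $T$ satisfying \eqref{eq:choice}.

For $l\ge1$, take for $L_l$ a positive constant multiple of $T$ with $L_l\le L_{l-1}/2$ and $C_6L_l<S_{l-1}/C_1$. This determines $m_l,A_l$. Let $S_l'$ be the largest dyadic number which satisfies \eqref{eq:choice} and does not exceed $\min(L_l,T/A)$. Let $S_l$ be the largest dyadic number not exceeding $S_l'/(C_1A_{l-1})$.

All these lengths and times lie between two positive constant multiples of $T$. Put $L=3L_0=RT$. Let $E$ be given by Proposition~\ref{prop:alternative} for a constant bounding all the ratios $2L_l/S_l$.

\emph{Step 2: discarded events.}
We may assume the following.
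\begin{enumerate}
\item[(i)] The conclusions of Propositions~\ref{prop:cause} and \ref{prop:alternative}, and the bound on the oscillation in \eqref{eq:regular}, hold for all $x_j$ with $j\le L$ and all dyadic times in $[S_{N+1},2T]$, whenever their hypotheses do. Here $\Lambda$ is one of the $2L_l$.
\item[(ii)] The total energy of the paths $x_j$, $j\le L$, is at most $CL_0/\eta$.
\item[(iii)] For $0\le l\le N$, the set $\mathcal B$ formed with $S_{l+1},L,m_l,A_l$ has at most $L_l/2$ elements.
\item[(iv)] If $j\le L$ and $x_j\in E$, then $o_j[S_{N+1},S_{N+1}']<\eps_1/4$.
\end{enumerate}
Indeed, (i) excludes polynomially many events of exponentially small probability. By Markov's inequality, (ii) and (iii) together fail with probability at most $(N+2)\eta$. Finally, (iv) fails with probability $o(1)$, by boundedly many applications of the second assertion of Theorem~\ref{thm:main2intro} to the system $E$.

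There are $O(T)$ numbers $o_j[S_l,S_l']$ with $j\le L$. So, for each path, we can choose $\eps\in[\eps_1/4,\eps_1/2]$ such that none of them lies in $[\eps-T^{-2},\eps)$.

\emph{Step 3: descent to earlier times.}
Suppose that some $j\le T$ is active at $T$. We claim that there are indices $j_0\le\dots\le j_{N+1}\le L$ such that
\[
j_{l+1}-j_l\le L_l,\qquad o_{j_l}[S_l,S_l']\ge\eps .
\]
Proposition~\ref{prop:cause}, applied at a dyadic time in $[S_0,T]$ which is regular for $x_j$, gives $j_0\le L_0$.

Suppose that $j_l$ has been found, with $l\le N$. Put $S=S_{l+1}$, $S'=S_{l+1}'$ and $I=[j_l,j_l+L_l]\subset[0,L]$. Let $\theta_j\in[S,\infty]$ be the first time $\tau$ with $o_j[S,\tau]\ge\eps$, or $\infty$ if there is none. Then $\theta_{j_l}\le S_l'$. We need an index $j\in I$ with $\theta_j\le S'$. Assume that there is none.

Call $j\ge j_l$ a \emph{record} if $\theta_j<\theta_i$ for all $j_l\le i<j$. For a record $j\in I$, we have $S'<\theta_j\le S_l'$. The choice of $\eps$ gives
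\begin{equation}\label{eq:moves}
o_j[S',\theta_j]\ge T^{-2}.
\end{equation}
This has two consequences.

First, $\beta_r(x_j)\ge S'/C_1\ge A_lS$. Otherwise, since $\beta_{r-1}(x_j)>2C_1T$ by admissibility, every time in $[S',2T]$ would be regular for $x_j$. Then (i) would contradict \eqref{eq:moves}.

Second, some $i\in(j,j+m(j)]$ has $\theta_i<\theta_j$, the reach being taken at $S$. Otherwise $o_i[S,\theta_j]\le\eps$ for all $i\in[j,j+m(j)]$. If $m(j)<C_4S$, this contradicts \eqref{eq:reach}. If $m(j)=C_4S$, choose a dyadic time in $[S,2^{C_3}S]\subset[S,S']$ which is regular for $x_j$. Proposition~\ref{prop:cause} at that time contradicts \eqref{eq:moves}.

By the second consequence, the intervals $[j,j+m(j)]$ attached to the records in $I$ cover $I$. By the first and (iii), those with $m(j)>m_l$ cover at most $L_l/2$ integers. Hence there are $n\ge L_l/(4m_l)$ records in $I$ with $m(j)\le m_l$.

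For such a record, put $\theta_j^-=\min_{j<i\le j+m_l}\theta_i<\theta_j$. By \eqref{eq:reach}, we have $o_j[S,\theta_j^-]\le\eps_1/8$. So $x_j$ travels a length at least $\eps_1/8$ during $[\theta_j^-,\theta_j)$. For $\tau$ in this interval, the least $i\ge j_l$ with $\theta_i\le\tau$ belongs to $(j,j+m_l]$. Thus each time lies in at most $m_l$ of these intervals, and their lengths sum to at most $m_lS_l'$. By the Cauchy--Schwarz inequality, the total energy is at least
\[
\Bigl(\frac{\eps_1}8\Bigr)^2\frac{n^2}{m_lS_l'}\ge\frac{cL_l^2}{m_l^3S_l'} .
\]
For large $C_5$, this contradicts (ii) and \eqref{eq:choice}. The claim is proved.

\emph{Step 4: approach to $E$.}
Put $j_*=j_{N+1}$. The $N+1$ intervals $[S_l/C_1,C_6L_l]$, $1\le l\le N+1$, are disjoint. One of them contains none of $\beta_0(x_{j_*}),\dots,\beta_{N-1}(x_{j_*})$. For this $l$, we have $j_*-j_l\le2L_l$. By \eqref{eq:Lipschitz}, there is $r'$ with
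\[
\beta_{r'}(x_{j_*})<S_l/C_1,\qquad\beta_{r'-1}(x_{j_l})\ge2C_1L_l .
\]
Apply Proposition~\ref{prop:alternative} to $x_{j_l}$, with $i=j_*-j_l$ and $\Lambda=2L_l$, at each dyadic time in $[S_l,S_l')$. Since $o_{j_l}[S_l,S_l']\ge\eps$, the second alternative occurs at one of them. We obtain $\tau\in[S_l,S_l']\subset[\sqrt T,T/A]$ with
\begin{equation}\label{eq:close}
\dist(x_j(\tau),E(\CC))\le e^{-\sqrt T}\qquad(j_*\le j\le T^2).
\end{equation}

It remains to treat the terms of the sequence for which the first index $j_E$ with $x_{j_E}\in E$ is at most $T^2$. By (iv) and the invariance of $E$, we have $j_E>j_*$. Thus \eqref{eq:close} holds for $j=j_E-1$, an index which does not depend on the path. The point $x_{j_E-1}$ lies outside $E$, in the system $X\cap f^{-1}(E)$ of dimension less than $\dim X$. By Theorem~\ref{thm:main2intro} for that system, Lemma~\ref{lem:near} applies with $\eta=0$. So this event has probability $o(1)$, and we discard it as well.
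\end{proof}

\section{Application to the Galois equidistribution conjecture}\label{sect:application}

We now complete the induction and deduce the conjecture.

\begin{Theorem}[Theorem~\ref{thm:main2intro}]\label{thm:main2}
Let $(X,f)$ be a system over $\QQ(t)$ and let $\delta>0$. Then $\Prob(o_0[T,\infty]\ge\delta)$ and $\Prob(\max_{j\le T}o_j[T,2T]\ge\delta)$ tend to $0$ as $T\to\infty$, uniformly in the preperiodic point.
\end{Theorem}

\begin{proof}
We use induction on $\dim X$. In dimension $0$ there are finitely many points, and the assertion is clear. By \eqref{eq:sum}, it suffices to prove $(H_0)$. We therefore assume $(H_{r+1})$ and prove $(H_r)$. This amounts to showing that $p(x,T)\to0$ along every admissible sequence, and we may pass to subsequences freely.

\emph{Step 1.} Suppose that there are indices $J$ and a constant $\gamma>0$ with
\[
J/T\to\infty,\qquad J\le T^2,\qquad\beta_r(x_J)\ge\gamma T .
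\]
Given $\eta$, let $A'$ be the constant in $(H_{r+1})$, and put $A=\max(1,A'/\gamma)$. By \eqref{eq:sum}, the points $x_J$ and the times $T/A$ satisfy the displayed hypothesis of Lemma~\ref{lem:near}, with $C_3\eta$ in place of $\eta$. Take $E$ from Proposition~\ref{prop:key}. Its conclusion is impossible for the terms with $x_J\in E$, and Lemma~\ref{lem:near} bounds its probability for the others. Hence
\[
\limsup p(x,T)\le(N+2+C_3)\eta ,
\]
and so $p(x,T)\to0$.

\emph{Step 2.} In general, choose $\lambda\to\infty$ with $\lambda\le\sqrt T$ and $\lambda T/\beta_{r-1}(x)\to0$. Put $J_0=\lceil\lambda T\rceil$. By Step 1, we may assume $\beta_r(x_{J_0})\le T$. Define
\[
a_n=\beta_r(x_{J_n}),\qquad J_{n+1}=J_n+\lceil a_n\min(\lambda,\sqrt{a_n})\rceil ,
\]
and stop at the first $n$ with $a_{n+1}\ge a_n/2$. Such an $n$ exists, because $\beta_r$ takes no value in $(0,\log2)$. Put $J=J_n$ and $a=a_n$. Then $\lambda T\le J\le4\lambda T$, and $\beta_{r-1}(x_J)/T\to\infty$ by \eqref{eq:Lipschitz}.

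We claim that $p(x_J,T')\to0$ along any subsequence and for any times $T'\le T$ which tend to infinity and are not regular for $x_J$. For such times, $a\ge T'/C_1$. If $a/T'\to\infty$, the claim follows from $(H_{r+1})$. If $a/T'$ is bounded, put $J'=J_{n+1}-J_n$. Then
\[
J'/T'\to\infty,\qquad J'\le T'^2,\qquad\beta_r(x_{J+J'})\ge T'/(2C_1),
\]
and Step 1 applies to the admissible sequence $(x_J,T')$. This proves the claim.

By the claim, \eqref{eq:sum} and a diagonal argument, the points $x_J$ and the times $T$ satisfy the displayed hypothesis of Lemma~\ref{lem:near} with $\eta=0$. As in Step 1, Proposition~\ref{prop:key} with $A=1$ now gives $\limsup p(x,T)\le(N+2)\eta$ for every $\eta>0$. Thus $(H_r)$ holds.
\end{proof}

\begin{Theorem}[Theorem~\ref{thm:main1intro}]\label{thm:main1}
Let $(X,f)$ be a geometrically integral system over a finitely generated field $K\subset\CC$. For every generic sequence $(x^{(n)})$ of preperiodic points, $\mu_{x^{(n)}}$ converges weakly to $\mu_X$.
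\end{Theorem}

\begin{proof}
If $K$ is a number field, this is Yuan's theorem \cite{Yu}. Otherwise, let $t_0$ be a transcendence basis, and regard $X$ as an integral system over $K_0=\QQ(t_0)$. The sequence remains generic. The set of complex points of this system is a disjoint union of $[K:K_0]$ parts, one of which is the original $X(\CC)$. On that part, the measures of points and the canonical measure are $[K:K_0]^{-1}$ times the original ones. So we may assume $K=K_0$.

Let $\varphi$ be continuous, and take $\sigma\in[S,S+1]$ uniformly at random. The law of $x^{(n)}(\infty)$ is $\mu_{x^{(n)}}$. By Theorem~\ref{thm:main2},
\[
\lim_{S\to\infty}\ \sup_n\bigl|\mu_{x^{(n)}}(\varphi)-\Ex\,\varphi(x^{(n)}(\sigma))\bigr|=0 .
\]
For fixed large $S$, Theorem~\ref{thm:average} gives $\Ex\,\varphi(x^{(n)}(\sigma))\to\Ex\,\mu_{X,t(\sigma)}(\varphi)$. The last quantity tends to $\mu_X(\varphi)$ as $S\to\infty$. This completes the proof.
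\end{proof}

\begin{Remark}
The same proof shows that $\mu_{x^{(n)}}\to\mu_Y$ whenever the preperiodic points $x^{(n)}$ are generic in an integral closed subscheme $Y\subset X$, which need not be preperiodic. Every sequence has a subsequence of this kind. Hence the weak closure of the set of all $\mu_x$ consists exactly of the canonical measures of the $Y$ with dense preperiodic points.
\end{Remark}

\begin{Remark}
In Theorem~\ref{thm:main2}, the algebraic independence of the coordinates of $t_0$ is essential. For $f_t(z)=z^2+tz$, all the points of $f_t^{-n}(0)$ specialize to $0$ at $t=0$. For small $t\ne0$, they equidistribute on the Julia set, which is close to the unit circle.
\end{Remark}

\appendix
\section{Extension to projective space}

The following variant of a lemma of Fakhruddin \cite{Fk} was used in \S\ref{sect:NC}.

\begin{Lemma}\label{lem:extension}
Let $(X,f)$ be a system over a field $K$ of characteristic zero. There is an embedding $X\subset\PP^N_K$, given by a power of $\mathcal L$, such that $f$ extends to an endomorphism of $\PP^N_K$ whose critical locus contains no component of $X$.
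\end{Lemma}

\begin{proof}
Embed $X$ by a high power of $\mathcal L$. We may assume that the forms of degree $d$ surject onto $H^0(X,\mathcal O(d))$ and that $\mathcal I_X(d)$ is globally generated. Choose forms $F_0,\dots,F_N$ of degree $d$ which restrict to the pull-backs of the coordinates by $f$. They may be altered by arbitrary sections of $\mathcal I_X(d)$.

They have no common zero on $X$. Vanishing at a given point outside $X$ imposes $N+1$ independent conditions on them, so a general choice has no common zero at all.

Since $f$ is finite and the characteristic is zero, each component of $X$ has a smooth geometric point at which $f|_X$ is immersive. At a lift of this point, $dF$ is injective on the tangent space of the cone over $X$. As $\mathcal I_X(d)$ is globally generated, $dF$ can be prescribed arbitrarily on a complement of that space. Hence it is invertible for a general choice. These are finitely many non-empty open conditions on an affine space over the infinite field $K$, and so they can be met over $K$.
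\end{proof}

\end{document}
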